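\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\U}{{\rm U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

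\begin{document}
\title{The Ramanujan conjecture for lattices in $\SU(n,1)$ and a spectral criterion for arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper asks which lattices of $\SU(n,1)$ can satisfy the naive Ramanujan conjecture at the archimedean place. We prove that, for $n\ge 20$, such a lattice has to be arithmetic and cocompact, and has to come from a division algebra of degree $n+1$ or $(n+1)/2$. The main step produces non-tempered automorphic forms for an arbitrary non-arithmetic lattice, out of the variation of Hodge structure carried by one of its Galois conjugates. The decay exponent of these forms is at most $8+o(1)$, whereas the tempered exponent is $n$.
\end{abstract}

\section{Introduction}
The archimedean part of the Ramanujan conjecture can be formulated without adeles or Hecke operators. Let $G$ be a non-compact simple Lie group and $\Gamma$ a lattice of $G$. The naive form of the conjecture for $\Gamma$ reads as follows.

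\begin{conj}\label{RC}
Every non-trivial irreducible subrepresentation of $L^2(\Gamma\backslash G)$ is tempered.
\end{conj}

For congruence subgroups of $\SL_2(\Z)$ this is Selberg's eigenvalue conjecture. For larger groups it often fails, even on the space of cusp forms, because of liftings from smaller groups (cf.~\cite{HP}). The forms of the general linear group are of special interest here, since cusp forms on $\GL(N)$ itself are expected to be tempered. Muto, Narita and Pitale \cite{MNP} constructed explicit CAP representations, non-tempered at finite places, of $\GL(2)$ over a definite quaternion algebra. The correspondence of Badulescu and Renard \cite{BR} also gives cusp forms on this group which are non-tempered at infinity. The real group in question is $\SL_2({\mathbb H})$, of rank one.

All other real forms of $\SL(N)$ of rank one are unitary groups $\SU(n,1)$, and they are our subject. For them Conjecture \ref{RC} is known to fail for sufficiently deep congruence subgroups of many arithmetic lattices (cf.~\cite{BW}, \cite{Li}, \cite{BLS}). On the other hand it is expected to hold for congruence lattices defined by a division algebra of prime degree $n+1$. Strong results in this direction are due to Clozel \cite{Cl} and to Bergeron and Clozel \cite[Section 10.3]{BC}.

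All these results start from an arithmetic structure, and a lattice of $\SU(n,1)$ is not known to have one. Non-arithmetic lattices exist for $n\le3$, and their existence for larger $n$ is a well-known open problem (cf.~\cite[Problem 9]{Ma}). We therefore reverse the question and ask what Conjecture \ref{RC} implies about an arbitrary lattice. Our main result is the following (cf.~Theorem \ref{main-thm}).

\begin{thm}
Let $n\ge20$ and let $\Gamma$ be a lattice of $\SU(n,1)$ for which Conjecture \ref{RC} holds. Then $\Gamma$ is arithmetic and cocompact, and the division algebra defining it has degree $n+1$ or $(n+1)/2$.
\end{thm}

Much less than temperedness is needed for arithmeticity. Let $\tau(\pi)\in[0,n]$ be the exponent of decay of the matrix coefficients of $\pi$, normalized so that $\pi$ is tempered exactly when $\tau(\pi)=n$. Let $\tau(\Gamma)$ be the infimum of $\tau(\pi)$ over the non-trivial irreducible $\pi\subset L^2(\Gamma\backslash G)$ (cf.~Definition \ref{tau-def}). We prove the following (cf.~Theorem \ref{nonarith-thm}, Theorem \ref{arith-thm}).

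\begin{thm}\label{intro-thm}
Let $\Gamma$ be a lattice of $\SU(n,1)$ with $n\ge2$.\\
(1) If $\Gamma$ is not arithmetic, then
\[
\tau(\Gamma)\bigl(2n-\tau(\Gamma)\bigr)\le\frac{16n(n+3)}{n-1}.
\]
In particular $\tau(\Gamma)<n$ for $n\ge20$, and $\tau(\Gamma)<9$ for $n\ge73$.\\
(2) If $\Gamma$ is arithmetic and its division algebra has degree $d<n/2$, then $L^2(\Gamma\backslash G)$ contains infinitely many inequivalent irreducible representations $\pi$ with $\tau(\pi)\le2d$.
\end{thm}

The essential part is (1). The known general criteria for the arithmeticity of these lattices are of a different nature. They are Margulis' criterion by the commensurator, and the criterion by totally geodesic submanifolds of Bader, Fisher, Miller and Stover \cite{BFMS} and Baldi and Ullmo \cite{BU}. Closer to ours are the works of Reznikov \cite{Re}, Klingler \cite{K1} and Yeung \cite{Ye}, which deduce superrigidity or arithmeticity for $n=2$ from hypotheses on cohomology. Closest is Klingler's paper \cite{K2}. There the absence of certain non-tempered holomorphic forms, namely symmetric differentials of small degree, is used to control representations of $\Gamma$ of dimension less than $n$. For arithmeticity one has to reach dimension $n+1$, and to tell the tautological representation from its Galois conjugates.

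Let us describe how this is done. By \cite{Si}, \cite{EG}, \cite{BU} and \cite{BFMS}, a non-arithmetic lattice has an unbounded non-trivial Galois conjugate which underlies a variation of Hodge structure. Let $\theta$ be its Higgs field. We show that a symmetric tensor $s$ with coefficients in a bundle of small rank must have large energy when $\tau(\Gamma)$ is large. The reason is that $(ss^*)^{1/2}$ no longer involves the coefficient bundle, so that it is a function on $\Gamma\backslash G$, and the small rank keeps it far from the constants. We then apply this to $\theta^2$, $\theta\nabla\theta$ and $\nabla\theta$, in this order. At each stage the preceding vanishing gives all non-linear terms of the Bochner formula a favorable sign. For the first two tensors this sign is Zuo's negativity of the kernel of a Higgs field \cite{Zu}, which is also used in \cite{BKT}. The outcome $\nabla\theta=0$ leads to superrigidity as in Corlette's work \cite{Co}.

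Part (2) uses a classical method, namely Poincar\'e series of Flensted-Jensen functions (cf.~\cite{FJ}, \cite{TW}, \cite{KK}). We give a direct proof, because we need the statement for $\Gamma$ itself and not only for a subgroup of finite index.

The paper is organized in the following way. Section 2 fixes the notation and the exponent $\tau(\Gamma)$. Section 3 contains the inequality for tensors of small rank, and Section 4 applies it to variations of Hodge structure. In Section 5 we construct the non-tempered forms for arithmetic lattices. In Section 6 we prove the main theorems and indicate what remains open.

\section{Basic notations}
\subsection{The Lie group and the complex hyperbolic space}
Let $n\ge2$ and $J:={\rm diag}(1_n,-1)$. We put
\[
G:=\{g\in\SL_{n+1}(\C)\mid g^*Jg=J\},\qquad K:={\rm S}(\U(n)\times\U(1))\simeq\U(n),
\]
and write $\g={\mathfrak k}\oplus\p$ for the Cartan decomposition. The space $G/K$ is the unit ball $\B\subset\C^n$, with origin $o$. We give it the metric $\sum g_{a\bar b}\,dz_ad\bar z_b$ with $g_{a\bar b}=-\partial_a\bar\partial_b\log(1-|z|^2)$, of holomorphic sectional curvature $-4$. This defines a norm on $\p=T_o\B$. For $g\in G$ we denote by $|g|$ the distance from $o$ to $go$.

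For $0\le\tau\le n$ we have the spherical function
\[
\varphi_\tau(g):=\int_{|\zeta|=1}\left(\frac{1-|z|^2}{|1-\langle z,\zeta\rangle|^2}\right)^{\tau/2}d\zeta\qquad(z=go),
\]
where $d\zeta$ is the invariant probability measure. Its Laplace eigenvalue is $\tau(2n-\tau)$, and the integrand is at least $e^{-\tau|g|}$. Writing $\varphi_\tau(t)$ for its value at $|g|=t$, we thus have
\begin{equation}\label{sph}
\varphi_\tau(t)\ge e^{-\tau t},\qquad \varphi_\tau(t)=1-\frac{\tau(2n-\tau)}{4n}t^2+O(t^4)\quad(t\to0).
\end{equation}

Throughout, $\Gamma$ is a lattice of $G$. It may have torsion and need not be cocompact. The invariant measures on $\Gamma\backslash G$ and $\Gamma\backslash\B$ have total mass one.

\subsection{Tensor fields}
From an orthonormal frame $X_1,iX_1,\dots,X_n,iX_n$ of $T\B$ we form the vectors $e_a:=\frac12(X_a-\sqrt{-1}\,iX_a)$ of type $(1,0)$, where $i$ is the complex structure. Indices $a,b,c$ refer to such a frame, and $\nabla_a,\nabla_{\bar a}$ are the components of the covariant derivative along $e_a,\bar e_a$. Iterated derivatives are understood tensorially. The Christoffel symbols of $\B$ are $(\delta_a^e\bar z_c+\delta_c^e\bar z_a)/(1-|z|^2)$. Hence a $(1,0)$-form $\xi$ satisfies
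\begin{equation}\label{curv}
[\nabla_a,\nabla_{\bar b}]\,\xi_c=\delta_{ab}\xi_c+\delta_{bc}\xi_a.
\end{equation}

Let $S^k$ be the $k$-th symmetric power of the holomorphic cotangent bundle. It is the homogeneous bundle attached to an irreducible representation $V_k$ of $K$, of dimension
\[
R_k:=\binom{n+k-1}{k}.
\]
Let $W$ be a $\Gamma$-equivariant Hermitian vector bundle on $\B$ with an invariant metric connection. A section $s$ of $S^k\otimes W$ is a symmetric family $(s_{a_1\cdots a_k})$ of vectors of $W$, and $|s|^2=\sum|s_{a_1\cdots a_k}|^2$. We call $s$ {\it admissible} if it is smooth and $\Gamma$-invariant, and if $s$ and each of its covariant derivatives are bounded. Since $\Gamma\backslash\B$ is complete and of finite volume, admissible sections can be integrated by parts. With $\|\cdot\|$ the $L^2$-norm on $\Gamma\backslash\B$, we define the energy
\[
\cE(s):=\sum_a\bigl(\|\nabla_as\|^2+\|\nabla_{\bar a}s\|^2\bigr)=\frac12\|\nabla s\|^2 .
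\]

\subsection{Automorphic representations}
\begin{defn}\label{tau-def}
For an irreducible unitary representation $\pi$ of $G$, let $\tau(\pi)$ be the supremum of those $\tau\in[0,n]$ for which all $K$-finite matrix coefficients of $\pi$ are $O(e^{-\tau|g|})$. Let $\tau(\Gamma)$ be the infimum in $[0,n]$ of $\tau(\pi)$, where $\pi$ runs over the non-trivial irreducible subrepresentations of $L^2(\Gamma\backslash G)$. We put
\[
\lambda(\Gamma):=\tau(\Gamma)\bigl(2n-\tau(\Gamma)\bigr).
\]
\end{defn}

By \cite{CHH}, $\pi$ is tempered if and only if $\tau(\pi)=n$. So Conjecture \ref{RC} says that $\tau(\Gamma)=n$, or equivalently that $\lambda(\Gamma)=n^2$. For any lattice of $G$, arithmetic or not, the orthogonal complement of the discrete part of $L^2(\Gamma\backslash G)$ is a direct integral of unitary principal series (cf.~\cite{La}, \cite{GR}), and these are tempered. Therefore the space $L^2_0(\Gamma\backslash G)$ of functions of mean zero is a direct integral of representations $\pi$ with $\tau(\pi)\ge\tau(\Gamma)$.

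Let $dX$ be the $K$-invariant probability measure on the unit sphere of $\p$, and let $\nu_t$ be its image in $G$ under $X\mapsto\exp tX$. We denote the right regular representation by ${\sf R}$. The next lemma uses a standard argument (cf.~\cite{CHH}).

\begin{lem}\label{average-lem}
For $0\le\tau<\tau(\Gamma)$, the operator ${\sf R}(\nu_t)$ on $L^2_0(\Gamma\backslash G)$ has norm at most $\varphi_\tau(t)$.
\end{lem}
\begin{proof}
It suffices to bound $\pi(\nu_t)$ for an irreducible $\pi$ with $\tau(\pi)>\tau$. This operator is self-adjoint. Since $\nu_t$ is invariant under conjugation by $K$, the functional equation of spherical functions gives $\int\varphi_\tau\,d\nu_t^{*j}=\varphi_\tau(t)^j$. For a $K$-finite vector $v$ we have $|\langle\pi(g)v,v\rangle|\le C_v\varphi_\tau(g)$ by \eqref{sph}. Hence
\[
\langle\pi(\nu_t)^{2j}v,v\rangle\le C_v\,\varphi_\tau(t)^{2j}\qquad(j\ge1).
\]
So the spectral measure of $v$ is supported in $[-\varphi_\tau(t),\varphi_\tau(t)]$. Such vectors $v$ are dense.
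\end{proof}

\section{An inequality for tensor fields of small rank}
The bundles $W$ that we shall meet are neither homogeneous nor unitarily flat, so the decomposition of $L^2(\Gamma\backslash G)$ says nothing directly about their sections. In this section we show that it does control sections of $S^k\otimes W$ when the rank of $W$ is less than that of $S^k$. We need the following inequality of Araki and Yamagami \cite{AY}, in which $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{lem}\label{AY-lem}
Let $x,y$ be linear maps between two finite dimensional Hilbert spaces. Then
\[
\bigl|(xx^*)^{1/2}-(yy^*)^{1/2}\bigr|^2\le2\,|x-y|^2.
\]
\end{lem}
\begin{proof}
Let $P,Q$ be Hermitian operators with orthonormal eigenbases $(u_i),(v_j)$ and eigenvalues $(p_i),(q_j)$. For any function $\phi$ we have
\[
|\phi(P)-\phi(Q)|^2=\sum_{i,j}|\phi(p_i)-\phi(q_j)|^2\,|\langle u_i,v_j\rangle|^2.
\]
When $\phi$ is the absolute value, this is at most $|P-Q|^2$. Now take $P=\begin{bmatrix}0&x\\x^*&0\end{bmatrix}$ and $Q=\begin{bmatrix}0&y\\y^*&0\end{bmatrix}$, and keep only the upper left block of $\phi(P)-\phi(Q)$.
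\end{proof}

\begin{prop}\label{rank-prop}
Suppose that $W$ has rank at most $r$. Then every admissible section $s$ of $S^k\otimes W$ satisfies
\[
\lambda(\Gamma)\Bigl(1-\frac r{R_k}\Bigr)\|s\|^2\le4\,\cE(s).
\]
\end{prop}
\begin{proof}
We may assume that $\tau(\Gamma)>0$. An element $g\in G$ identifies the fiber of $S^k$ at $go$ with $V_k$. So $s$ gives a linear map $s(g):W_{go}^*\to V_k$. We put
\[
\Phi(g):=\bigl(s(g)s(g)^*\bigr)^{1/2},\qquad \Phi_0(g):=\Phi(g)-\frac{\tr\Phi(g)}{R_k}\,1_{V_k}.
\]
These are bounded continuous functions on $\Gamma\backslash G$ with values in $\End(V_k)$. Under right translation by $K$ they transform by conjugation. The mean of $\Phi_0$ therefore commutes with $K$. As its trace is zero, it vanishes by Schur's lemma. Thus the entries of $\Phi_0$ lie in $L^2_0(\Gamma\backslash G)$.

The operator $\Phi(g)$ has rank at most $r$ and norm $|s(g)|$. Hence $(\tr\Phi(g))^2\le r|s(g)|^2$, and
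\begin{equation}\label{lower}
\|\Phi_0\|^2\ge\Bigl(1-\frac r{R_k}\Bigr)\|s\|^2.
\end{equation}

Let $X\in\p$ be a unit vector. The identifications given by $g\exp uX$ are parallel along the geodesic $u\mapsto g\exp(uX)o$. We trivialize $W$ along this geodesic by parallel transport, which does not affect $\Phi$. Lemma \ref{AY-lem} and the Cauchy--Schwarz inequality then give
\[
|\Phi_0(g\exp tX)-\Phi_0(g)|^2\le2t\int_0^t|\nabla_Xs|^2(g\exp uX)\,du .
\]
We integrate over $g$ and $X$. Since $\dim\p=2n$, the right hand side becomes $2t^2\|\nabla s\|^2/(2n)=2t^2\cE(s)/n$. For $\tau<\tau(\Gamma)$, Lemma \ref{average-lem} now yields
\begin{align*}
(1-\varphi_\tau(t))\|\Phi_0\|^2&\le\|\Phi_0\|^2-\langle{\sf R}(\nu_t)\Phi_0,\Phi_0\rangle\\
&=\frac12\int\|{\sf R}(\exp tX)\Phi_0-\Phi_0\|^2\,dX\le\frac{t^2}{n}\,\cE(s).
\end{align*}
Letting $t\to0$ and using \eqref{sph}, we get $\tau(2n-\tau)\|\Phi_0\|^2\le4\cE(s)$. We let $\tau\to\tau(\Gamma)$ and apply \eqref{lower}.
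\end{proof}

\section{Variations of Hodge structure on the ball}
\subsection{The Higgs field}
Let $\rho:\Gamma\to\SL_{n+1}(\C)$ be a representation. Let $\cH:=\B\times\C^{n+1}$, with the trivial connection ${\mathbb D}$ and the diagonal action of $\Gamma$. We recall the following notion (cf.~\cite[Section 4]{Si}).

\begin{defn}\label{VHS-def}
We say that $\rho$ {\it underlies a variation of Hodge structure} if there are a $\rho(\Gamma)$-invariant Hermitian form $Q$ on $\C^{n+1}$ and a smooth $\Gamma$-invariant $Q$-orthogonal decomposition $\cH=\bigoplus_{p\in\Z}\cH^p$ with the following properties.
\begin{enumerate}
\item The form $(-1)^pQ$ is positive definite on $\cH^p$. The sum of these forms is called the Hodge metric.
\item We have ${\mathbb D}=\nabla+\theta+\theta^*$. Here $\nabla$ is a metric connection preserving each $\cH^p$, the Higgs field $\theta$ is a $(1,0)$-form whose components $\theta_a$ map $\cH^p$ to $\cH^{p-1}$, and $\theta^*$ is its adjoint for the Hodge metric.
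\end{enumerate}
\end{defn}

We fix such data for the rest of this section. Separating the equation ${\mathbb D}^2=0$ by type and degree, we obtain
\begin{equation}\label{higgs}
[\theta_a,\theta_b]=0,\qquad\nabla_{\bar b}\theta_a=0,\qquad\nabla_a\theta_b=\nabla_b\theta_a,\qquad[\nabla_a,\nabla_{\bar b}]=-[\theta_a,\theta_b^*]\ \text{ on }\cH.
\end{equation}
In particular
\[
\psi_{ab}:=\nabla_a\theta_b
\]
is a section of $S^2\otimes\End\cH$. We give $\End\cH$ the inner product $\tr(xy^*)$.

\begin{lem}\label{bounded-lem}
The Higgs field $\theta$ is admissible.
\end{lem}
\begin{proof}
The period map is a holomorphic horizontal map from $\B$ to a period domain, which is homogeneous under $\U(Q)$. The holomorphic sectional curvature of this domain in horizontal directions is bounded above by a negative constant (cf.~\cite[Section 9]{GS}). By the Schwarz lemma on complex geodesics, the period map is Lipschitz.

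Given $x\in\B$, we use $G$ to move $x$ to $o$, and $\U(Q)$ to move its image to a fixed base point. The period map then sends a fixed ball around $o$ into a fixed bounded coordinate chart. By Cauchy's estimates its derivatives at $o$ are bounded independently of $x$. The covariant derivatives of $\theta$ at $o$ are continuous functions of these.
\end{proof}

All tensors formed below from $\theta$, $\theta^*$ and their derivatives are therefore admissible.

\begin{lem}\label{bochner-lem}
For an admissible section $s$ of $S^k\otimes\End\cH$ we have
\[
\cE(s)=2\sum_a\|\nabla_{\bar a}s\|^2+k(n+1)\|s\|^2+\sum_a\bigl(\|[\theta_a,s]\|^2-\|[\theta_a^*,s]\|^2\bigr).
\]
\end{lem}
\begin{proof}
Integration by parts gives
\[
\sum_a\bigl(\|\nabla_as\|^2-\|\nabla_{\bar a}s\|^2\bigr)=\int_{\Gamma\backslash\B}\sum_a\langle[\nabla_a,\nabla_{\bar a}]s,s\rangle .
\]
By \eqref{curv}, each of the $k$ indices of $s$ contributes $(n+1)|s|^2$ to the integrand. By \eqref{higgs}, the commutator $[\nabla_a,\nabla_{\bar a}]$ acts on $\End\cH$ as $T_a^*T_a-T_aT_a^*$, where $T_a=[\theta_a,\,\cdot\,]$ and $T_a^*=[\theta_a^*,\,\cdot\,]$. This gives the last term.
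\end{proof}

\subsection{Vanishing of three tensors}
In the rest of this section we assume that
\begin{equation}\label{gap}
\lambda(\Gamma)>\frac{16n(n+3)}{n-1}.
\end{equation}
We put $W_j:=\bigoplus_p\Hom(\cH^p,\cH^{p-j})$. This subbundle of $\End\cH$ is preserved by $\nabla$ and by $\Gamma$.

\begin{lem}\label{vanish-lem}
Let $k\in\{2,3\}$ and $j\in\{1,2\}$. Let $s$ be an admissible section of $S^k\otimes W_j$ such that
\[
[\theta_a,s]=0\ \text{ for all }a,\qquad\sum_a\|\nabla_{\bar a}s\|^2\le k\|s\|^2.
\]
Then $s=0$.
\end{lem}
\begin{proof}
Lemma \ref{bochner-lem} gives $\cE(s)\le k(n+3)\|s\|^2$. To bound the rank of $W_j$, divide the integers $p$ into two classes according to the parity of $\lfloor p/j\rfloor$. Then $p$ and $p-j$ lie in different classes. So the rank of $W_j$ is at most a product of two non-negative integers with sum $n+1$, and thus at most $r:=(n+1)^2/4$. We have
\[
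1-\frac r{R_2}=\frac{n-1}{2n},\qquad1-\frac r{R_3}=1-\frac{3(n+1)}{2n(n+2)}\ge\frac{3(n-1)}{4n},
\]
where the last inequality is equivalent to $n^2\ge n$. In both cases $1-r/R_k\ge k(n-1)/(4n)$. If $s\ne0$, Proposition \ref{rank-prop} gives
\[
\lambda(\Gamma)\,\frac{k(n-1)}{4n}\le4k(n+3),
\]
which contradicts \eqref{gap}.
\end{proof}

\begin{prop}\label{parallel-prop}
Under the assumption \eqref{gap} we have $\nabla\theta=0$.
\end{prop}
\begin{proof}
In view of \eqref{higgs} we have to show that $\psi=0$. We use Lemma \ref{vanish-lem} three times.

{\it Step 1}: By \eqref{higgs}, the products $\theta_a\theta_b$ form a section of $S^2\otimes W_2$, which commutes with every $\theta_c$ and is annihilated by every $\nabla_{\bar c}$. Hence
\begin{equation}\label{square}
\theta_a\theta_b=0\quad\text{for all }a,b.
\end{equation}
This simplifies the derivative of $\psi$. Indeed \eqref{curv} and \eqref{higgs} give
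\[
\nabla_{\bar b}\psi_{ac}=-[\nabla_a,\nabla_{\bar b}]\theta_c=[[\theta_a,\theta_b^*],\theta_c]-\delta_{ab}\theta_c-\delta_{bc}\theta_a,
\]
and by \eqref{square} this becomes
\begin{equation}\label{dbar-psi}
\nabla_{\bar b}\psi_{ac}=\theta_a\theta_b^*\theta_c+\theta_c\theta_b^*\theta_a-\delta_{ab}\theta_c-\delta_{bc}\theta_a.
\end{equation}

{\it Step 2}: Applying $\nabla_c$ to \eqref{square}, we get
\[
\chi_{abc}:=\theta_a\psi_{bc}=-\psi_{ac}\theta_b.
\]
The first expression is symmetric in $b,c$ and the second in $a,c$. So $\chi$ is a section of $S^3\otimes W_2$. The two expressions and \eqref{square} also show that $\theta_e\chi=\chi\theta_e=0$ for all $e$. Every term on the right of \eqref{dbar-psi} begins with a component of $\theta$, and so
\[
\nabla_{\bar e}\chi_{abc}=\theta_a\nabla_{\bar e}\psi_{bc}=0.
\]
Hence $\chi=0$ by Lemma \ref{vanish-lem}. In particular $[\theta_a,\psi]=0$ for all $a$.

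{\it Step 3}: We put
\[
u_a:=\sum_b\psi_{ab}\theta_b^*,\qquad v_a:=\sum_b\theta_b^*\psi_{ab}.
\]
We apply $\nabla_b$ to \eqref{dbar-psi} and sum over $b$. Since $\nabla_b\theta_b^*=(\nabla_{\bar b}\theta_b)^*=0$, the result is
\[
-\sum_b\nabla_b\nabla_{\bar b}\psi_{ac}=2\psi_{ac}-u_a\theta_c-u_c\theta_a-\theta_av_c-\theta_cv_a.
\]
We now pair this with $\psi_{ac}$ and integrate. We have
\[
\sum_{a,c}\tr(u_a\theta_c\psi_{ac}^*)=\sum_a|u_a|^2,\qquad\sum_{a,c}\tr(\theta_av_c\psi_{ac}^*)=\sum_c|v_c|^2,
\]
and therefore
\[
\sum_b\|\nabla_{\bar b}\psi\|^2=2\|\psi\|^2-2\|u\|^2-2\|v\|^2\le2\|\psi\|^2.
\]
Together with Step 2, this shows that the section $\psi$ of $S^2\otimes W_1$ satisfies both conditions of Lemma \ref{vanish-lem}. Thus $\psi=0$.
\end{proof}

\subsection{Superrigidity}
\begin{thm}\label{superrigid-thm}
Suppose that $\Gamma$ satisfies \eqref{gap} and that $\rho:\Gamma\to\SL_{n+1}(\C)$ underlies a variation of Hodge structure. Then either $\rho(\Gamma)$ is bounded, or $\rho$ is equivalent to the tautological representation or its dual, up to a twist by a character. In the second case $\tr\Ad\rho(\gamma)=\tr\Ad\gamma$ for all $\gamma\in\Gamma$.
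\end{thm}
\begin{proof}
The Hodge metric is a family of positive Hermitian forms on $\C^{n+1}$. Its determinant is constant because $\tr\theta=0$. So it defines a $\rho$-equivariant map
\[
f:\B\longrightarrow Y:=\SL_{n+1}(\C)/\SU(n+1).
\]
The bundle $f^*TY$, with the Levi-Civita connection, is the bundle of traceless Hermitian endomorphisms of $\cH$ with the connection $\nabla$, and $df$ is a constant multiple of $\theta+\theta^*$. By Proposition \ref{parallel-prop}, $f$ is totally geodesic.

If $f$ is constant then $\rho(\Gamma)$ is bounded. Otherwise $f$ is induced by a non-zero homomorphism $\g\to{\mathfrak{sl}}_{n+1}(\C)$. As the complexification of $G$ is simply connected, this integrates to a homomorphism $\iota:G\to\SL_{n+1}(\C)$. It satisfies $f(gx)=\iota(g)f(x)$, and it carries $\exp\p$ to transvections along geodesics of $f(\B)$. Being non-trivial and of dimension $n+1$, the representation $\iota$ is equivalent to the tautological one or to its dual.

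For $\gamma\in\Gamma$ the element $\iota(\gamma)^{-1}\rho(\gamma)$ fixes $f(\B)$ pointwise. It therefore commutes with $\iota(\exp\p)$, and hence with $\iota(G)$. By Schur's lemma it is a scalar.
\end{proof}

\section{Construction of non-tempered forms for arithmetic lattices}
\subsection{Arithmetic lattices}\label{arith-sec}
We recall the classification of the arithmetic lattices of $G$, which goes back to Weil (cf.~\cite{BC}). Let $F$ be a totally real field and $F'$ a totally imaginary quadratic extension of $F$. Let $D$ be a central division algebra of degree $d$ over $F'$, with an involution inducing the conjugation of $F'/F$. Let $\cG$ be the special unitary group of a Hermitian form on $D^m$, where $md=n+1$. Assume that $\cG(F_{v_0})\simeq G$ at one real place $v_0$, and that $\cG$ is compact at the other real places. Every arithmetic lattice is commensurable with the image of $\cG({\mathcal O}_F)$ for some such data. We then say that it is {\it of type} $(m,d)$. It can fail to be cocompact only when $F=\Q$ and $d=1$.

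In this section $\Gamma$ is of type $(m,d)$ with $2d<n$. We have $D^m\otimes_FF_{v_0}\simeq M_{n+1,d}(\C)$, on which $G$ acts by left multiplication. Since $D^m$ is dense in this space, it contains a vector $X_0$ with $X_0^*JX_0$ positive definite. After changing the identification by an element of $\GL_d(\C)$ on the right, we may assume that $X_0$ belongs to
\[
{\mathcal X}:=\{X\in M_{n+1,d}(\C)\mid X^*JX=1_d\}.
\]
Choose a $\Z$-lattice $\Lambda\subset D^m$ containing $X_0$, and a normal subgroup $\Gamma_1\subset\Gamma\cap\cG(F)$ of finite index in $\Gamma$ which preserves $\Lambda$. The orbit $\Gamma_1X_0$ lies in $\Lambda$ and is bounded at the real places other than $v_0$. Hence
\begin{equation}\label{count}
\#\{X\in\Gamma X_0\mid |X|\le T\}=O(T^{2d(n+1)})\qquad(T\ge1).
\end{equation}

\subsection{An eigenfunction of the Casimir operator}
For $X\in M_{n+1,d}(\C)$, let $A$ be the matrix of its first $n$ rows and $b$ its last row. Let $A_1$ consist of the first $d$ rows of $A$, and $A_2$ of the last $d$ rows of $A$. For an integer $l\ge1$ we define, where $A$ has rank $d$,
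\[
f_l(X):=\frac{(\det A_1)^l\,(\overline{\det A_2})^l}{\det(A^*A)^{2l+n-d}}.
\]
The numerator is an extreme weight vector for $K\simeq\U(n)$, and the denominator is $K$-invariant. So $f_l$ generates the irreducible representation $\mu_l$ of $K$ whose highest weight $(l,\dots,l,0,\dots,0,-l,\dots,-l)$ has $d$ entries $l$ and $d$ entries $-l$.

On ${\mathcal X}$ we have $\det(A^*A)=1+|b|^2$ and $|X|^2=d+2|b|^2$. Since $A_1^*A_1+A_2^*A_2\le A^*A$, the concavity of $\log\det$ gives $|\det A_1\det A_2|\le2^{-d}\det(A^*A)$. Thus
\begin{equation}\label{f-bound}
|f_l(X)|\le2^{-dl}(1+|b|^2)^{-(l+n-d)}\qquad(X\in{\mathcal X}).
\end{equation}

Let $\Omega:=\sum_{i,j}E_{ij}E_{ji}$ be the Casimir element of ${\mathfrak{gl}}_{n+1}(\C)$. On functions invariant under the unitary scalars, such as $f_l$, it agrees with the Casimir element of $\g$ for the trace form.

\begin{lem}\label{casimir-lem}
We have $\Omega f_l=2d(l-1)(l+n-d)f_l$.
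\end{lem}
\begin{proof}
We treat the entries of $X$ and of $Y:=X^*J$ as independent variables. Then $\Omega$ acts as $\sum_{i,j}(P_{ij}-Q_{ij})(P_{ji}-Q_{ji})$, where
\[
P_{ij}:=\sum_{\alpha=1}^dX_{i\alpha}\frac{\partial}{\partial X_{j\alpha}},\qquad Q_{ij}:=\sum_{\beta=1}^dY_{\beta j}\frac{\partial}{\partial Y_{\beta i}}.
\]
With $e_{\alpha\beta}:=\sum_iX_{i\alpha}\,\partial/\partial X_{i\beta}$ we have
\[
\sum_{i,j}P_{ij}P_{ji}=\sum_{\alpha,\beta}e_{\alpha\beta}e_{\beta\alpha}+(n+1-d)\sum_\alpha e_{\alpha\alpha}.
\]
Under $X\mapsto Xu$ with $Y$ fixed, $f_l$ is multiplied by $(\det u)^\kappa$, where $\kappa=-(l+n-d)$. So this operator multiplies $f_l$ by $d\kappa(\kappa+n+1-d)=d(l-1)(l+n-d)$. The same holds for $\sum Q_{ij}Q_{ji}$. The mixed terms are
\[
-2\sum_{\alpha,\beta}(YX)_{\beta\alpha}\Delta_{\alpha\beta},\qquad\Delta_{\alpha\beta}:=\sum_j\frac{\partial^2}{\partial X_{j\alpha}\partial Y_{\beta j}}.
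\]
It remains to see that $\Delta_{\alpha\beta}f_l=0$.

We write $f_l=pqw$ with $p=(\det A_1)^l$, $q=(\overline{\det A_2})^l$ and $w=(\det T)^{-c}$, where $T=A^*A$ and $c=2l+n-d$. For $j\le n$ we have
\[
\frac{\partial w}{\partial X_{j\alpha}}=-cw\,(T^{-1}A^*)_{\alpha j},\qquad\frac{\partial w}{\partial Y_{\beta j}}=-cw\,(AT^{-1})_{j\beta}.
\]
As $\tr(AT^{-1}A^*)=d$, this gives $\Delta_{\alpha\beta}w=c(c-n+d)\,w\,(T^{-1})_{\alpha\beta}$. Next, $e_{\gamma\alpha}p=l\delta_{\gamma\alpha}p$, and similarly for $q$. So the term of $\Delta_{\alpha\beta}(pqw)$ in which $p$ and $w$ are differentiated, and the term in which $w$ and $q$ are differentiated, both equal $-cl\,f_l\,(T^{-1})_{\alpha\beta}$. The term in which $p$ and $q$ are differentiated vanishes, since they involve different rows. Altogether
\[
\Delta_{\alpha\beta}f_l=c(c-n+d-2l)\,f_l\,(T^{-1})_{\alpha\beta}=0.\qedhere
\]
\end{proof}

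\subsection{The Poincar\'e series}
We define
\[
F_l(g):=\sum_{X\in\Gamma X_0}f_l(g^{-1}X).
\]

\begin{prop}\label{poincare-prop}
For all sufficiently large $l$, the function $F_l$ is a non-zero element of $L^2(\Gamma\backslash G)$. It has $K$-type $\mu_l$, and $\Omega F_l=2d(l-1)(l+n-d)F_l$.
\end{prop}
\begin{proof}
By \eqref{count} and \eqref{f-bound} the series converges locally uniformly for large $l$. So $F_l$ is a continuous function on $\Gamma\backslash G$ of $K$-type $\mu_l$. By Lemma \ref{casimir-lem} it satisfies the differential equation as a distribution, and it is smooth by elliptic regularity.

Square integrability needs a proof only when $F=\Q$ and $d=1$. Then $\Lambda$ is a lattice of $\C^{n+1}$. Up to a constant, $|F_l|$ is bounded by a finite sum of $\Gamma$-translates of the $\Gamma_1$-invariant function
\[
M(g):=\sum_{X\in\Lambda}(1+|g^{-1}X|)^{-2l}.
\]
The singular values of $g$ are $e^{|g|},1,\dots,1,e^{-|g|}$. Hence $M(g)=O(e^{2|g|})$ for large $l$. The points of $\Gamma_1\backslash\B$ at distance at least $t$ from the image of $o$ have measure $O(e^{-2nt})$. Since $n\ge3$, the function $M$ is square integrable.

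For the non-vanishing, let $\B_X\subset\B$ be the set of negative lines orthogonal to the columns of $X\in{\mathcal X}$. It is a ball of dimension $n-d$, and the last row of $g^{-1}X$ vanishes if and only if $go\in\B_X$. The group $G$ is transitive on ${\mathcal X}$, and the stabilizer of $X_0$ is transitive on $\B_{X_0}$. Moreover $\B_{X_0}$ is not covered by countably many balls $\B_X$ different from it. So we can choose $g$ with the following two properties.
\begin{enumerate}
\item The matrix $g^{-1}X_0$ has $A_1=A_2=2^{-1/2}1_d$, and its other rows are zero.
\item If $X\in\Gamma X_0$ and $go\in\B_X$, then $X\in X_0\U(d)$.
\end{enumerate}
For $X\in X_0\U(d)$ we have $2^{dl}f_l(g^{-1}X)=1$. For every other $X\in\Gamma X_0$, \eqref{f-bound} shows that $2^{dl}f_l(g^{-1}X)\to0$ as $l\to\infty$. By dominated convergence,
\[
\lim_{l\to\infty}2^{dl}F_l(g)=\#\bigl(\Gamma X_0\cap X_0\U(d)\bigr)\ge1.\qedhere
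\]
\end{proof}

We recall two facts on an irreducible unitary representation $\pi$ of $G$ and an irreducible finite dimensional representation $U$ of $G$.
\begin{enumerate}
\item[(a)] If $\Omega$ acts on $\pi$ and on $U$ by the same scalar, then $H^q(\g,K;\pi\otimes U)=\Hom_K(\wedge^q\p,\pi\otimes U)$ (cf.~\cite[II.3.1]{BW}).
\item[(b)] If $H^q(\g,K;\pi\otimes U)\ne0$ for some $q<n$, then $\tau(\pi)\le q$. Indeed $\pi$ is then a module $A_{\mathfrak q}(\lambda)$ whose Levi subgroup has non-compact factor $\SU(n-j,1)$ with $j\le q$, and its Langlands parameter gives $\tau(\pi)=j$ (cf.~\cite[Theorems 5.5, 5.6 and 6.16]{VZ}).
\end{enumerate}

\begin{thm}\label{arith-thm}
Let $\Gamma$ be an arithmetic lattice of type $(m,d)$ with $2d<n$. Then $L^2(\Gamma\backslash G)$ contains infinitely many inequivalent irreducible representations $\pi$ with $\tau(\pi)\le2d$.
\end{thm}
\begin{proof}
Let $U_l$ be the self-dual representation of $G$ whose highest weight has $d$ entries $l-1$, $d$ entries $1-l$, and zeros otherwise. The operator $\Omega$ acts on it by
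\[
2\sum_{i=1}^d(l-1)(l+n+1-2i)=2d(l-1)(l+n-d).
\]
The restriction of $U_l$ to $K$ contains $\mu_{l-1}$, and $\wedge^{2d}\p_\C$ contains $\mu_1$. So their tensor product contains $\mu_l$.

On functions of a fixed $K$-type, $\Omega$ is, up to constants, the Laplacian of a Hermitian bundle over the complete space $\Gamma\backslash\B$. It is thus essentially self-adjoint, and $F_l$ is an eigenvector of its closure. Hence almost every $\pi$ in the spectral decomposition of $F_l$ contains $\mu_l$ and has the same Casimir eigenvalue as $U_l$. By (a) and (b) such a $\pi$ has $\tau(\pi)\le2d<n$. As the continuous spectrum is tempered, some such $\pi$ occurs discretely. Different values of $l$ give different Casimir eigenvalues.
\end{proof}

\section{The lattices satisfying the Ramanujan conjecture}
\subsection{Galois conjugates of a non-arithmetic lattice}
Let $L:=\Q(\tr\Ad\gamma\mid\gamma\in\Gamma)\subset\R$. This is a number field, and $\Ad\Gamma$ is a Zariski dense subgroup of $\cG_\Gamma(L)$ for an $L$-form $\cG_\Gamma$ of the adjoint group of $G$. For a torsion-free subgroup $\Gamma_1$ of finite index, $\Gamma_1\backslash\B$ is a smooth quasi-projective variety (cf.~\cite[Sections 1.1 and 2.2]{BU}). We use the following known results.
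\begin{enumerate}
\item[(i)] The field $L$ is totally real. The lattice $\Gamma$ is arithmetic if and only if $\cG_\Gamma\otimes_{L,\sigma}\R$ is compact for every embedding $\sigma:L\to\R$ other than the identity. This is \cite[Theorem 1.5]{BFMS}, see also \cite[Theorem 1.3.1]{BU}. It rests on the integrality theorem of Esnault and Groechenig \cite{EG}.
\item[(ii)] We have $H^1(\Gamma_1,{\mathfrak{sl}}_{n+1}(\C))=0$. This is due to Weil in the cocompact case and to Garland and Raghunathan \cite{GR} in general (cf.~\cite[Section 4.1]{BU}).
\item[(iii)] An irreducible rigid $\SL_N(\C)$-local system on a smooth quasi-projective variety underlies a polarized complex variation of Hodge structure (cf.~\cite[Lemma 4.5]{Si}, \cite[Chapter 10]{Mo}). On an irreducible local system the Hodge decomposition is unique up to a shift of the indices (cf.~\cite[Proposition 1.13]{De}).
\end{enumerate}
The next proposition is essentially contained in \cite[Section 4.2]{BU}. We include the argument in order to allow torsion in $\Gamma$.

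\begin{prop}\label{conjugate-prop}
Suppose that $\Gamma$ is not arithmetic. Then there is a representation $\rho:\Gamma\to\SL_{n+1}(\C)$ with unbounded image, which underlies a variation of Hodge structure, and such that $\tr\Ad\rho(\gamma)\ne\tr\Ad\gamma$ for some $\gamma\in\Gamma$.
\end{prop}
\begin{proof}
By (i) there is an embedding $\sigma$ of $L$, other than the identity, at which $\cG_\Gamma$ is non-compact. We extend $\sigma$ to an automorphism of $\C$, and define $\rho(\gamma)$ by applying $\sigma$ to the entries of $\gamma$. Then $\tr\Ad\rho(\gamma)=\sigma(\tr\Ad\gamma)$, which differs from $\tr\Ad\gamma$ for some $\gamma$. The representation $\Ad\rho$ is equivalent to the one given by $\Gamma\to(\cG_\Gamma\otimes_{L,\sigma}\R)(\R)$. The image of the latter is Zariski dense in a non-compact real simple group, so it is unbounded.

Let $\Gamma_1$ be a torsion-free normal subgroup of finite index. Irreducibility and the vanishing in (ii) are preserved by $\sigma$. So $\rho|_{\Gamma_1}$ is irreducible and rigid. By (iii) we obtain $\Gamma_1$-invariant data $Q$ and $(\cH^p)$ as in Definition \ref{VHS-def}.

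An element $\gamma\in\Gamma$ normalizes $\Gamma_1$, and so carries these data to another polarized variation on the same local system. By the uniqueness in (iii) it preserves the decomposition up to a shift. The shift is zero, since the finite set $\{p\mid\cH^p\ne0\}$ is unchanged. By Schur's lemma $\gamma$ multiplies $Q$ by a scalar. This scalar is positive because each $\cH^p$ is preserved, and it equals one because $\det\rho(\gamma)=1$. Thus the data are $\Gamma$-invariant.
\end{proof}

\subsection{Arithmeticity}
\begin{thm}\label{nonarith-thm}
Let $n\ge2$ and let $\Gamma$ be a non-arithmetic lattice of $\SU(n,1)$. Then
\[
\tau(\Gamma)\bigl(2n-\tau(\Gamma)\bigr)\le\frac{16n(n+3)}{n-1}.
\]
For $n\ge20$, the space $L^2(\Gamma\backslash G)$ has a non-trivial irreducible subrepresentation $\pi$ which is not tempered. For $n\ge73$ we can take $\pi$ with $\tau(\pi)<9$.
\end{thm}
\begin{proof}
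If the inequality fails, then \eqref{gap} holds, and the representation of Proposition \ref{conjugate-prop} contradicts Theorem \ref{superrigid-thm}. The function $\tau(2n-\tau)$ is increasing on $[0,n]$. The bound is less than $n^2$ when $n^2-17n-48>0$, which holds for $n\ge20$. It is less than $9(2n-9)$ when $2n^2-147n+81>0$, which holds for $n\ge73$.
\end{proof}

\begin{thm}\label{main-thm}
Let $n\ge20$ and let $\Gamma$ be a lattice of $\SU(n,1)$ such that every non-trivial irreducible subrepresentation of $L^2(\Gamma\backslash G)$ is tempered. Then $\Gamma$ is a cocompact arithmetic lattice of type $(1,n+1)$ or $(2,\frac{n+1}2)$. When $n$ is even, only the first type occurs.
\end{thm}
\begin{proof}
By Theorem \ref{nonarith-thm}, $\Gamma$ is arithmetic, say of type $(m,d)$. If $m\ge3$ then $2d\le2(n+1)/3<n$, and Theorem \ref{arith-thm} gives non-trivial non-tempered subrepresentations. Hence $m\le2$. In particular $d>1$, and $\Gamma$ is cocompact (cf.~Section \ref{arith-sec}). The last assertion follows from $md=n+1$.
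\end{proof}

\begin{rem}
\begin{enumerate}
\item We do not prove Conjecture \ref{RC} for any lattice. When $n+1$ is prime, Arthur's conjectures predict it for the congruence lattices of type $(1,n+1)$. Granting this, Theorem \ref{main-thm} determines, for such $n\ge20$, exactly which commensurability classes contain a lattice satisfying the conjecture.

\item The type $(2,\frac{n+1}2)$ is the unitary analogue of the group studied in \cite{MNP}. It lies just outside the range of Theorem \ref{arith-thm}, and we do not know whether every lattice of this type violates the conjecture.

\item The representation in Theorem \ref{nonarith-thm} is detected by a function with values in the traceless part of $\End(V_2)$ or $\End(V_3)$. We do not claim that it is spherical, nor that it is cuspidal when $\Gamma$ is not cocompact. In particular we leave open whether Selberg's bound for the Laplacian on functions alone implies arithmeticity. The theorem gives no information for $n\le19$, and so none about the non-arithmetic lattices known at present.
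\end{enumerate}
\end{rem}

\end{document}
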